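\documentclass[11pt]{amsart}
\usepackage{amssymb,a4wide,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\Eff}{\overline{\operatorname{Eff}}}
\newcommand{\ratl}{\dashrightarrow}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\PsAut}{PsAut}
\DeclareMathOperator{\GL}{GL}
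\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\vcd}{vcd}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[Cohomological dimension of automorphism groups]
{On the cohomological dimension of automorphism groups of rationally connected varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the discrete group through which the automorphisms or pseudo-automorphisms of a complex projective variety act on its N\'eron--Severi group. For rationally connected varieties, we bound the virtual cohomological dimension of this group in terms of the dimension alone. This bounds the rank of its abelian subgroups and the integers $m$ for which it contains a lattice of $\SO(m,1)$. The proof uses the Mori chamber decomposition for adjoint classes and the boundedness of Fano varieties.
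\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

We study how large the discrete symmetry group of a rationally connected variety of given dimension can be. For a complex projective variety $X$, let $\Aut^*(X)$ be the image of $\Aut(X)$ in $\GL(N^1(X))$. For smooth $X$ it is the quotient of $\Aut(X)/\Aut^0(X)$ by a finite subgroup. If $X$ is normal and $\Q$-factorial, the group $\PsAut(X)$ of pseudo-automorphisms also acts on $N^1(X)$, and we write $\PsAut^*(X)$ for its image. These are groups of integral matrices. However, the size of the matrices is unbounded already for rational surfaces, and $\Aut^*(X)$ need not be finitely generated for smooth rational $X$, see \cite{DOY}.

The standard restrictions in terms of $n=\dim X$ come from the Hodge index theorem. By Dinh--Sibony \cite{DS}, a free abelian group of automorphisms whose nontrivial elements have positive entropy has rank at most $n-1$. A lattice in a simple Lie group of real rank $r\geq 2$ can act with infinite image on cohomology only if $r\leq n-1$, see \cite{CZ}. These results leave two cases open: abelian groups of zero entropy, and lattices in $\SO(m,1)$, whose real rank is one for every $m$. For rational surfaces, the rank in the first case is at most $8$ by the work of Gizatullin \cite{Giz}, and Coble surfaces give lattices with $m=9$, see \cite{CD}. For irrational surfaces the rank is unbounded, see Example~\ref{ex:elliptic}. This raises the question whether the rank and the integer $m$ are bounded for rationally connected varieties of a fixed dimension $n\geq 3$.

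We answer both parts by bounding a single invariant, the virtual cohomological dimension.

\begin{theorem}[See Theorem~\ref{thm:bound}, Corollary~\ref{cor:aut}, Proposition~\ref{prop:surfaces}]\label{thm:main}
For every $n$ there is an integer $c(n)$ such that
\[
\vcd\Aut^*(X)\leq c(n)
\]
for every rationally connected complex projective variety $X$ of dimension $n$. If $X$ is normal and $\Q$-factorial, then also $\vcd\PsAut^*(X)\leq c(n)$. One can take $c(2)=8$, and this value is optimal.
\end{theorem}

No assumption is made on the Picard number, on the positivity of $-K_X$, or on finite generation of the group.

\begin{corollary}[See Section~\ref{sec:lattices}]\label{cor:main}
Let $X$ be a rationally connected projective variety of dimension $n$, and let $\Gamma$ be one of the groups in Theorem~\ref{thm:main}.
\begin{enumerate}
\item Every solvable subgroup of $\Gamma$ has Hirsch length at most $c(n)$. In particular, every abelian subgroup has rank at most $c(n)$.
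\item If $\Gamma$ contains a group isomorphic to a lattice in $\SO(m,1)$, then $m\leq c(n)+1$.
\item If $\Gamma$ contains a group isomorphic to a lattice in a connected noncompact simple Lie group with trivial center, then the associated symmetric space has dimension at most $2c(n)$. Hence only finitely many such Lie groups occur for each $n$.
\end{enumerate}
\end{corollary}

For an arbitrary variety we obtain a bound that depends only on the birational class.

\begin{theorem}[See Theorem~\ref{thm:bound}]\label{thm:general}
Let $X$ be a normal $\Q$-factorial complex projective variety of dimension $n$, and let $Z_0$ be a quasi-minimal model of the base of its maximal rationally connected fibration. Then
\[
\vcd\PsAut^*(X)\leq c(n)+\rho(Z_0).
\]
\end{theorem}

The constant $c(n)$ is expressed through Picard numbers of certain Fano type varieties, see \eqref{eq:cn}. For $n\geq 3$ we prove that it is finite, but we do not compute it.

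\subsection{Plan of the proof and of the paper}
Let $W$ be a smooth projective uniruled variety and $A$ a nef and big class on $W$. Scale $A$ so that $K_W+A$ lies on the boundary of the pseudo-effective cone. The minimal model program then produces a fibration whose generic fiber is of Fano type. We forget the base and all special fibers, and record only the set $\Sigma(A)$ of divisors that survive on the generic fiber. The proof has two steps.
\begin{itemize}
\item Let $W$ vary in its birational class, and let $A$ vary too. The sets $\Sigma(A)$, ordered by inclusion, form a contractible simplicial complex. The Picard number of the generic fiber drops along every strict inclusion, so boundedness of Fano varieties bounds the dimension of this complex.
\item The stabilizer of a vertex acts birationally on the base of the fibration, and we repeat the construction there. We end up with groups that preserve a tower of Fano type fibrations. In the birational group such stabilizers can be very large, but we show that their pseudo-automorphisms act on $N^1(X)$ through a finite group when $X$ is rationally connected.
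\end{itemize}
Section~\ref{sec:groups} collects background material. In Section~\ref{sec:adjoint} we introduce the sets $\Sigma(A)$. The first step is carried out in Section~\ref{sec:complex} and the second in Section~\ref{sec:towers}. The results stated above are proven in Section~\ref{sec:bound}.

\subsection{Earlier work}
The idea of studying Mori fiber spaces through the non-big boundary of a polytope of adjoint classes is that of Hacon--McKernan \cite{HM}. It rests on Shokurov's geography of models, as established in \cite{BCHM}. Kaloghiros \cite{Kal} and Blanc--Lamy--Zimmermann \cite{BLZ} used it to describe the relations among Sarkisov links. Closest to our first step is the work of He \cite{He}, who constructs a contractible CW complex whose vertices and edges are the Mori fiber spaces and the Sarkisov links. That complex is in general infinite-dimensional, since a fibration can have arbitrarily many reducible fibers. This is the reason why we pass to generic fibers. We give a direct proof of contractibility which does not use \cite{He}.

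Prokhorov and Shramov \cite{PS14,PS16} combined the minimal model program, boundedness of Fano varieties, and induction on the base in order to bound \emph{finite} groups of birational maps. Our induction follows their pattern, and we use their quasi-minimal models. For rational surfaces, the bound $8$ can also be obtained from the classical fact that $\Aut^*(X)$ lies in a Weyl group of type $E_k$. In dimension at least three we are not aware of an earlier bound in the literature, even for the rank of abelian subgroups.

\subsection*{Notation and conventions}
Varieties are irreducible and defined over $\C$ unless another field is named. A projective variety is called rationally connected if a resolution is. We write $N^1(X)$ for the real vector space of $\R$-Cartier divisors modulo numerical equivalence, $\rho(X)$ for its dimension, and $\Eff(X)$ for the pseudo-effective cone. This cone is closed and contains no line, and its interior consists of the big classes. A point is not uniruled, and the zero class on a point counts as ample. A birational self-map $g$ acts on rational functions by $h\mapsto h\circ g^{-1}$.

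\section{Groups of pseudo-automorphisms}\label{sec:groups}

This section contains the standard facts on which the proof relies.

\subsection{The action on the N\'eron--Severi space}\label{sec:action}
Let $X$ be normal, projective, and $\Q$-factorial, and let $p\colon W\to X$ be a resolution. If $D\equiv 0$ on $W$, then $D=p^*p_*D$ by the negativity lemma. Thus $p_*\colon N^1(W)\to N^1(X)$ is well defined, and the classes of Weil divisors form a lattice in $N^1(X)$. If $\pi\colon X\ratl Z$ is a dominant rational map to a projective variety and $q=\pi\circ p$ is a morphism, we obtain a linear map $\pi^*=p_*q^*\colon N^1(Z)\to N^1(X)$.

A \emph{pseudo-automorphism} of $X$ is a birational self-map which is an isomorphism in codimension one. The group $\PsAut(X)$ permutes the prime divisors of $X$. It acts on $N^1(X)$, preserving the lattice and the cone $\Eff(X)$. A pseudo-automorphism that fixes an ample class sends some ample divisor to an ample divisor. It identifies their section rings and is therefore an automorphism.

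\begin{lemma}\label{lem:cone}
Let $V$ be a finite-dimensional real vector space, and let $C\subset V$ be a closed convex cone which has nonempty interior and contains no line. If $\Gamma\subset\GL(V)$ preserves $C$ and a lattice, then $\Gamma$ acts properly discontinuously on the interior of $C$. In particular, $\Gamma$ is finite if it fixes an interior point.
\end{lemma}

\begin{proof}
Put $B_x=(C-x)\cap(x-C)$, so that $gB_x=B_{gx}$. When $x$ runs through a compact subset $K$ of the interior, the sets $B_x$ contain a fixed ball around $0$ and are contained in another one. Hence the elements $g\in\Gamma$ with $gK\cap K\neq\emptyset$ form a bounded set of integral matrices.
\end{proof}

\subsection{Cohomological dimension}
We refer to \cite{Ser} for the following. Every subgroup $\Gamma\subset\GL_k(\Z)$ has a torsion-free subgroup $\Gamma'$ of finite index. The number $\vcd\Gamma:=\cd\Gamma'$ does not depend on the choice of $\Gamma'$, and it does not increase on passing to subgroups. A group acting freely and properly discontinuously on a contractible $m$-manifold has $\cd\leq m$. If a group $\Gamma$ acts on a contractible simplicial complex, and the stabilizer $\Gamma_\sigma$ of every simplex $\sigma$ fixes $\sigma$ pointwise, then
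\begin{equation}\label{eq:cd}
\cd\Gamma\leq\sup_\sigma\,(\cd\Gamma_\sigma+\dim\sigma),
\end{equation}
see \cite[Proposition~11]{Ser}.

\subsection{The rationally connected quotient}\label{sec:mrc}
The maximal rationally connected (MRC) fibration $X\ratl Z_0$ is characterized, up to birational equivalence, by two properties: its general fiber is rationally connected, and $Z_0$ is not uniruled. A composition of fibrations with rationally connected general fibers again has rationally connected general fibers. Both facts follow from \cite{GHS}.

By \cite[Section~4]{PS14}, every non-uniruled variety has a \emph{quasi-minimal model}. This is a normal $\Q$-factorial projective model, and every birational map between two quasi-minimal models is an isomorphism in codimension one. We always take $Z_0$ to be such a model. Then $\rho(Z_0)$ is a birational invariant of $X$, and every birational self-map of $Z_0$ is a pseudo-automorphism. If $X$ is rationally connected, then $Z_0$ is a point and $\rho(Z_0)=0$.

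\section{Birational geometry of adjoint classes}\label{sec:adjoint}

In this section we attach a Fano type variety over a function field to every nef and big class on a uniruled variety. We describe its prime divisors in terms of the pseudo-effective cone.

\subsection{Polarizations}
Let $L$ be a finitely generated extension of $\C$. A \emph{model} of $L$ is a smooth projective variety $W$ together with an identification $\C(W)=L$. Any two models are dominated by a third.

\begin{definition}
A \emph{polarization} of $L$ is a nef and big class $A\in N^1(W)$ on some model $W$, where we identify $A$ with its pullbacks to all models dominating $W$.
\end{definition}

Positive linear combinations of polarizations are polarizations, and $\Aut(L/\C)$ acts on the set of polarizations. For an effective $\R$-divisor $\Delta$ on $W$, let $\mult\Delta$ be the maximum of its multiplicities at the points of $W$.

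\begin{lemma}\label{lem:small}
Let $A$ be a nef and big class on a model $W$, and let $\eta>0$. Then there are an ample $\Q$-divisor $H$ and effective $\R$-divisors $\Delta\equiv A$ and $\Delta'\equiv A-H$ with $\mult\Delta<\eta$ and $\mult\Delta'<\eta$.
\end{lemma}

\begin{proof}
An ample class is a positive combination of very ample classes. Using smooth members of high multiples of these, we can represent it by an effective $\R$-divisor of arbitrarily small multiplicity. Now write $A\equiv A'+E$ with $A'$ ample and $E\geq 0$. For $0<\delta<1$, the class $A-\delta E\equiv(1-\delta)A+\delta A'$ is ample. Choose $\delta$ with $\mult(\delta E)<\eta/2$, and then choose $H$ so small that $A-\delta E-H$ is still ample.
\end{proof}

If $\mult\Delta<1$, then $(W,\Delta)$ is klt, see \cite[Proposition~9.5.13]{Laz}. If $\mult\Delta<1/2$, then all log discrepancies of $(W,\Delta)$ exceed $1/2$, because they are the averages of those of $(W,0)$ and $(W,2\Delta)$.

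\subsection{Critical polarizations}
For the rest of this section, $L$ is the function field of a uniruled variety of dimension $d\geq 1$. Then $K_W$ is not pseudo-effective for any model $W$. We call a polarization $A$ \emph{critical} if $K_W+A$ is pseudo-effective but not big. For a morphism of models $\mu\colon W_1\to W$ we have
\begin{equation}\label{eq:discrepancy}
K_{W_1}+\mu^*A=\mu^*(K_W+A)+E_\mu,
\end{equation}
where $E_\mu$ is effective and its components are exactly the $\mu$-exceptional prime divisors. Thus being critical does not depend on $W$.

For every polarization $A$ there is a unique $t(A)>0$ such that $t(A)A$ is critical. The class $K_W+tA$ is big for $t>t(A)$, and it is not pseudo-effective for $t<t(A)$. Both conditions are open, so $t$ is continuous on the set of nef and big classes in $N^1(W)$.

For $\alpha,\beta\in\Eff(W)$ we write
\[
\alpha\preceq\beta\quad\text{if}\quad\beta-\varepsilon\alpha\in\Eff(W)\text{ for some }\varepsilon>0.
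\]
This relation is transitive, and the classes $\alpha\preceq\beta$ form a convex cone. If $\alpha\preceq\beta$ and $\alpha$ is big, then $\beta$ is big.

\begin{definition}\label{def:fano}
Let $A\in N^1(W)$ be a critical polarization. Identifying prime divisors with the valuations of $L$ they define, we put
\[
\Sigma(A):=\{E\subset W\text{ prime divisor}\mid E\not\preceq K_W+A\}.
\]
For an arbitrary polarization we put $\Sigma(A):=\Sigma(t(A)A)$. A set of valuations of this form is called a \emph{Fano model} of $L$. The \emph{base field} of a Fano model $\Sigma$ is
\[
F(\Sigma):=\{h\in L^*\mid v(h)=0\text{ for all }v\in\Sigma\}\cup\{0\}.
\]
\end{definition}

The set $\Sigma(A)$ does not depend on $W$. Indeed, let $A$ be critical and let $\mu$ be as in \eqref{eq:discrepancy}. Every $\mu$-exceptional prime divisor $E_1$ satisfies $E_1\preceq E_\mu\preceq K_{W_1}+\mu^*A$. If $E_1$ is the strict transform of $E\subset W$, then $E\preceq K_W+A$ implies $E_1\preceq\mu^*E\preceq K_{W_1}+\mu^*A$, and the converse follows by applying $\mu_*$. In particular, $\Sigma(gA)=g\Sigma(A)$ for $g\in\Aut(L/\C)$.

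The terminology is explained by the following construction.

\begin{construction}\label{con:mmp}
Let $A\in N^1(W_0)$ be critical. By Lemma~\ref{lem:small} there is an effective $\Delta\equiv A$ with $\mult\Delta<1/2$. The pair $(W_0,\Delta)$ is klt, $\Delta$ is big, and $K_{W_0}+\Delta$ is pseudo-effective. By \cite[Theorem~1.2 and Corollary~3.9.2]{BCHM}, such a pair has a $\Q$-factorial log terminal model $W_0\ratl W'$, on which $K_{W'}+\Delta'$ is semiample. Here $\Delta'$ is the pushforward of $\Delta$. Thus
\[
K_{W'}+\Delta'\sim_\R f^*H,
\]
where $f\colon W'\to Z$ is a surjective morphism with connected fibers onto a normal projective variety, and $H$ is an ample $\R$-divisor on $Z$. As $K_{W_0}+\Delta$ is not big, $\dim Z<d$. We denote the generic fiber of $f$ by $Y$ and the geometric generic fiber by $\overline Y$.

Let $W$ be a model dominating $W_0$ such that $\varphi\colon W\to W'$ is a morphism. A $\varphi$-exceptional prime divisor is either exceptional over $W_0$, or the strict transform of a divisor contracted by $W_0\ratl W'$. So \eqref{eq:discrepancy} and the definition of a log terminal model give
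\begin{equation}\label{eq:zariski}
K_W+A\equiv\varphi^*f^*H+R,
\end{equation}
where $R$ is effective and its components are exactly the $\varphi$-exceptional prime divisors.
\end{construction}

\begin{proposition}\label{prop:structure}
In the situation of Construction~\ref{con:mmp}, the following hold.
\begin{enumerate}
\item\label{it:divisors} The set $\Sigma(A)$ is the set of prime divisors of $Y$, and $F(\Sigma(A))=\C(Z)$.
\item\label{it:fano} The variety $Y$ is normal, projective, and $\Q$-factorial, and $-K_Y$ is big. The variety $\overline Y$ is rationally connected, and $\Pic(\overline Y)$ is finitely generated, of rank bounded in terms of $d$.
\item\label{it:base} The polarization $H(A)$ of $F(\Sigma(A))$ defined by $H$ depends only on $A$.
\end{enumerate}
\end{proposition}

\begin{proof}
\eqref{it:divisors} Let $W'_z$ be a general fiber of $f$, let $e\geq 1$ be its dimension, and let $G$ be an ample divisor on $W'$. The linear form
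\[
\lambda(\alpha):=\varphi_*\alpha\cdot G^{e-1}\cdot W'_z
\]
is nonnegative on $\Eff(W)$, and it vanishes on $K_W+A$ by \eqref{eq:zariski}. Let $E\subset W$ be a prime divisor. If $E$ defines a prime divisor of $Y$, then $\lambda(E)>0$, so $E\not\preceq K_W+A$. Otherwise, $E$ is $\varphi$-exceptional or does not dominate $Z$. In the first case $E\preceq R$. In the second case $E$ is a component of the pullback of a hypersurface section of $Z$, so $E\preceq\varphi^*f^*H$. In both cases $E\preceq K_W+A$. This proves the first claim. The second follows because a rational function without zeros or poles on the normal projective variety $Y$ lies in $H^0(Y,\mathcal O_Y)=\C(Z)$.

\eqref{it:fano} The first assertions are inherited from $W'$, since $-K_Y\sim_\R\Delta'|_Y$ and $\Delta'$ is big. Let $\overline\Delta$ be the restriction of $\Delta'$ to $\overline Y$. Log discrepancies do not decrease on passing to a log terminal model. Hence $(\overline Y,\overline\Delta)$ is $\frac12$-lc, $\overline\Delta$ is big, and $K_{\overline Y}+\overline\Delta\sim_\R0$. Write $\overline\Delta\sim_\R G'+E'$ with $G'$ ample and $E'\geq0$. Then $(\overline Y,(1-\delta)\overline\Delta+\delta E')$ is a klt log Fano pair for small $\delta>0$. So $\overline Y$ is rationally connected by \cite{Zha}, and $H^1(\overline Y,\mathcal O_{\overline Y})=0$ by Kawamata--Viehweg vanishing. Thus $\Pic(\overline Y)$ is finitely generated of rank $\rho(\overline Y)$.

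The algebraic closure of $\C(Z)$ is isomorphic to $\C$ as a field, so we may regard $\overline Y$ as a complex variety. By Birkar's theorem \cite[Corollary~1.2]{Bir}, for fixed $\varepsilon>0$ the projective varieties of a fixed dimension which carry a big boundary $B$ with $K+B\sim_\R 0$ and $\varepsilon$-lc singularities form a bounded family. In a bounded family the second Betti number is bounded, and hence so is $\rho(\overline Y)$.

\eqref{it:base} Consider two outcomes of the construction, indexed by $i=1,2$. By \eqref{it:divisors}, $Z_1$ and $Z_2$ have the same function field inside $L$. Choose a model $\widetilde Z$ dominating both, and choose a model $W$ which serves for both constructions and maps to $\widetilde Z$. Put $P_i=\varphi_i^*f_i^*H_i$. Then $R_1-R_2\equiv P_2-P_1$ is $\varphi_1$-nef, and $\varphi_{1*}(R_2-R_1)\geq0$. The negativity lemma gives $R_2\geq R_1$. By symmetry $R_1=R_2$, so $P_1\equiv P_2$. As $N^1(\widetilde Z)\to N^1(W)$ is injective, $H_1$ and $H_2$ have the same pullback to $N^1(\widetilde Z)$.
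\end{proof}

For an arbitrary polarization we put $H(A):=H(t(A)A)$. By \eqref{it:base}, an automorphism of $L/\C$ which fixes $A$ preserves the subfield $F(\Sigma(A))$ and fixes its polarization $H(A)$.

\subsection{The rank of a Fano model}
For a Fano model $\Sigma$, let $\Cl(\Sigma)$ be the cokernel of the map $L^*\to\bigoplus_{v\in\Sigma}\Z$ given by $h\mapsto(v(h))_v$. We write $\rk\Sigma$ for the rank of this abelian group.

\begin{lemma}\label{lem:rank}
The rank of a Fano model of $L$ is positive and bounded in terms of $d$. If $\Sigma'\subsetneq\Sigma$ are Fano models of $L$, then $\rk\Sigma'<\rk\Sigma$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:structure} we have $\Cl(\Sigma)=\Cl(Y)$. Since $Y$ is $\Q$-factorial, $\Cl(Y)_\Q=\Pic(Y)_\Q\subset\Pic(\overline Y)_\Q$, which gives the upper bound. Every prime divisor of $Y$ has positive degree with respect to an ample divisor, so its class has infinite order. Thus $\rk\Sigma\geq1$. The natural surjection $\Cl(\Sigma)\to\Cl(\Sigma')$ kills the class of every $v\in\Sigma\setminus\Sigma'$, so the rank drops.
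\end{proof}

Let $\rho_d$ be the largest rank of a Fano model of the function field of a uniruled variety of dimension $d$. The constant in our theorems is
\begin{equation}\label{eq:cn}
c(n):=\sum_{d=1}^n(\rho_d-1),\qquad c(0):=0.
\end{equation}

\section{Construction of the complex}\label{sec:complex}

We keep the field $L$ of the previous section. Our goal is Proposition~\ref{prop:contractible}, which says that the Fano models of $L$ form a contractible complex. It follows from a convexity property and a semicontinuity property of the map $A\mapsto\Sigma(A)$.

\begin{lemma}\label{lem:convex}
Let $A$ and $B$ be polarizations with $\Sigma(A)\subset\Sigma(B)$. Then $\Sigma(aA+bB)=\Sigma(A)$ for all $a>0$ and $b\geq0$.
\end{lemma}

\begin{proof}
After rescaling, $A$ and $B$ are critical and $a+b=1$. Put $D_A=K_W+A$ and $D_B=K_W+B$ on a sufficiently high model $W$. By \eqref{eq:zariski}, $D_B$ is the class of an effective $\R$-divisor. Each component $E$ of this divisor satisfies $E\preceq D_B$. Thus $E\notin\Sigma(B)$, hence $E\notin\Sigma(A)$, which means $E\preceq D_A$. We conclude that $D_B\preceq D_A$. Therefore the class
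\[
D:=K_W+aA+bB=aD_A+bD_B
\]
satisfies $D\preceq D_A\preceq D$. So $D$ is pseudo-effective and not big, and a prime divisor $E$ satisfies $E\preceq D$ if and only if $E\preceq D_A$.
\end{proof}

\begin{lemma}\label{lem:semicontinuous}
Let $B_1,\dots,B_k$ be polarizations, let $S\subset\R^k$ be the standard simplex, and put $A_s=\sum s_iB_i$ for $s\in S$. Then every $s\in S$ has a neighborhood in which all points $s'$ satisfy $\Sigma(A_{s'})\subset\Sigma(A_s)$.
\end{lemma}

\begin{proof}
Choose a model $W$ on which all $B_i$ are defined. Put
\[
D(a):=K_W+\sum a_iB_i,\qquad \sE:=\{a\in\R_{\geq0}^k\mid D(a)\in\Eff(W)\},\qquad a^0:=t(A_s)s\in\sE.
\]
We may assume that $a^0_1>0$. Choose a compact box $Q$ which is a neighborhood of $a^0$ in $\R^k_{\geq0}$, and on which $a_1\geq\delta$ for some rational number $\delta>0$.

We claim that $\sE\cap Q$ is a polytope. By Lemma~\ref{lem:small}, there are an ample $\Q$-divisor $H$ and effective $\R$-divisors
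\[
\Delta_0\equiv H,\qquad\Delta_1\equiv B_1-H,\qquad\Delta_i\equiv B_i\quad(i\geq2)
\]
of arbitrarily small multiplicity. Let $G\sim_\Q\delta H$ be a general effective ample $\Q$-divisor with small coefficient, and put $\Delta(a)=(a_1-\delta)\Delta_0+\sum_{i\geq 1}a_i\Delta_i$. Then $D(a)\equiv K_W+G+\Delta(a)$, and we can arrange that $(W,G+\Delta(a))$ is klt for all $a\in Q$. Let $V$ be the real vector space spanned by the components of the $\Delta_i$. By \cite[Corollary~1.1.5]{BCHM}, the effective $\Delta\in V$ for which $K_W+G+\Delta$ is log canonical and pseudo-effective form a polytope. The set $\sE\cap Q$ is its preimage under the affine map $Q\to V$, $a\mapsto\Delta(a)$. This proves the claim.

Near $a^0$, the polytope $\sE\cap Q$ agrees with a cone with vertex $a^0$. So if $a\in\sE$ is close to $a^0$, then $2a-a^0\in\sE$. For such $a$ the class $2D(a)-D(a^0)=D(2a-a^0)$ is pseudo-effective, and hence $D(a^0)\preceq D(a)$. As $t$ is continuous, this applies to $a=t(A_{s'})s'$ for all $s'$ close to $s$. Then $E\preceq D(a^0)$ implies $E\preceq D(a)$, which is the desired inclusion.
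\end{proof}

For a partially ordered set $P$, let $|P|$ be the simplicial complex whose simplices are the finite chains in $P$. We also regard $P$ itself as a topological space, for which the sets $P_{\leq q}=\{p\mid p\leq q\}$ form a basis of open sets. We use the following results of McCord \cite[Theorems~2 and~6]{McC}. There is a weak homotopy equivalence $|P|\to P$. Moreover, the sets $P_{\leq q}$ are contractible, and a continuous map $\sigma\colon S\to P$ is a weak homotopy equivalence if every $\sigma^{-1}(P_{\leq q})$ is contractible.

\begin{proposition}\label{prop:contractible}
Let $\sA$ be a nonempty set of polarizations of $L$ which is closed under positive linear combinations. Order the set $P(\sA):=\{\Sigma(A)\mid A\in\sA\}$ by inclusion. Then $|P(\sA)|$ is contractible and has dimension at most $\rho_d-1$.
\end{proposition}

\begin{proof}
The bound on the dimension follows from Lemma~\ref{lem:rank}.

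Let $B_1,\dots,B_k\in\sA$. With the notation of Lemma~\ref{lem:semicontinuous}, let $P\subset P(\sA)$ be the image of the map $\sigma\colon s\mapsto\Sigma(A_s)$. That lemma says that $\sigma\colon S\to P$ is continuous. Take $q\in P$ and choose $s\in S$ with $\sigma(s)=q$. If $\sigma(s')\leq q$, then Lemma~\ref{lem:convex} gives
\[
\sigma\bigl((1-b)s'+bs\bigr)=\sigma(s')\qquad\text{for }0\leq b<1.
\]
Hence $\sigma^{-1}(P_{\leq q})$ is star-shaped with center $s$. By McCord's results, $|P|$ is weakly equivalent to $S$, and so it is contractible.

The subcomplex $|P|$ contains every simplex of $|P(\sA)|$ whose vertices are among the $\Sigma(B_i)$. Thus every finite subcomplex of $|P(\sA)|$ lies in a contractible subcomplex. It follows that $|P(\sA)|$ is contractible.
\end{proof}

\section{Towers of Fano models}\label{sec:towers}

Let $X$ be a normal $\Q$-factorial projective variety and $L=\C(X)$. In this section we control the stabilizers that remain after iterating the construction of Section~\ref{sec:complex}. Here it is essential that the group acts on $X$ by pseudo-automorphisms.

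\begin{definition}
A \emph{tower} is a chain of fields $L=F_0\supset F_1\supset\dots\supset F_k$ with $k\geq 0$, together with Fano models $\Sigma_i$ of $F_i$ such that $F_{i+1}=F(\Sigma_i)$ for $0\leq i<k$. A subgroup of $\PsAut(X)$ \emph{preserves} the tower if it preserves all $F_i$ and all $\Sigma_i$.
\end{definition}

\subsection{Vertical divisors}
Let $\C\subset F\subset L$ be a subfield. We call a prime divisor $E\subset X$ \emph{$F$-vertical} if $\ord_E$ is nontrivial on $F$. Let $\sC_F\subset N^1(X)$ be the closed convex cone generated by the classes of the $F$-vertical prime divisors, and let $\sV_F$ be its linear span. The cone $\sC_F$ lies in $\Eff(X)$, so it contains no line. The space $\sV_F$ is spanned by lattice vectors, and $\sV_L=N^1(X)$. A pseudo-automorphism preserving $F$ preserves $\sC_F$ and $\sV_F$.

For a nonempty finite set $T\subset L^*$ we define a Weil divisor on $X$ by
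\[
M_T:=-\sum_E\Bigl(\min_{h\in T}\ord_Eh\Bigr)E.
\]
If $h\neq0$ is a $\C$-linear combination of elements of $T$, then $M_T+\dv(h)\geq0$. Writing $TT'$ for the set of products, we have
\begin{equation}\label{eq:MT}
M_{TT'}=M_T+M_{T'},\qquad M_{hT}\sim M_T,\qquad g(M_T)=M_{gT}
\end{equation}
for $h\in L^*$ and $g\in\PsAut(X)$. We say that $T$ \emph{generates} $F$ if $1\in T$ and $F=\C(T)$.

\begin{lemma}\label{lem:vertical}
Suppose that $T$ generates $F$. Then $[M_T]$ is an interior point of $\sC_F\subset\sV_F$. Consequently, a subgroup of $\PsAut(X)$ which preserves $F$ and fixes $[M_T]$ acts on $\sV_F$ through a finite group.
\end{lemma}

\begin{proof}
The divisor $M_T$ is effective and its components are $F$-vertical, so $[M_T]\in\sC_F$. Let $E$ be an $F$-vertical prime divisor, and let $h_0\in T$ have minimal order along $E$. The valuation $\ord_E$ is nonnegative on the ring $\C[h_0^{-1}T]$ and nontrivial on its fraction field $F$. Hence this ring contains an element $u\neq0$ with $\ord_Eu>0$. For large $m$, the function $uh_0^m$ is a linear combination of products of $m$ elements of $T$. So the divisor
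\[
mM_T+\dv(uh_0^m)
\]
is effective. Its components are $F$-vertical, and its coefficient along $E$ is $\ord_Eu\geq 1$. Thus both $m[M_T]-[E]$ and $m[M_T]+[E]$ lie in $\sC_F$. Letting $[E]$ run through a basis of $\sV_F$ gives the first claim. The second follows from Lemma~\ref{lem:cone}.
\end{proof}

\subsection{Stabilizers of towers}

\begin{proposition}\label{prop:tower}
Let $G\subset\PsAut(X)$ be a subgroup preserving a tower $L=F_0\supset\dots\supset F_k$. Suppose that $F_k=\C(Z)$ for a normal projective variety $Z$, that $G$ acts on $Z$ by automorphisms, and that it acts trivially on $N^1(Z)$. Then the image of $G$ in $\PsAut^*(X)$ is finite.
\end{proposition}

\begin{proof}
We show by descending induction on $i$ that $G$ acts on $\sV_{F_i}$ through a finite group. The case $i=0$ is the proposition.

Let $i=k$. If $Z$ is a point, then $\sV_{F_k}=0$. Otherwise, let $H$ be an effective very ample divisor on $Z$, and let $T\subset F_k$ be a basis of $H^0(Z,\mathcal O_Z(H))$ containing $1$. Then $T$ generates $F_k$. As $|H|$ is base point free, we have $M_T=\pi^*H$, where $\pi\colon X\ratl Z$ is the natural map and $\pi^*$ is as in Section~\ref{sec:action}. For $g\in G$, the set $gT$ is a basis of the same kind for the divisor $gH\equiv H$. Hence
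\[
g(M_T)=M_{gT}=\pi^*(gH)\equiv\pi^*H=M_T,
\]
and Lemma~\ref{lem:vertical} applies.

For the inductive step, put $F=F_{i+1}$ and $F'=F_i$. After passing to a subgroup of finite index, we may assume that $G$ acts trivially on $\sV_F$. By Proposition~\ref{prop:structure}, $\Sigma_i$ is the set of prime divisors of a normal projective $F$-variety $Y$ with function field $F'$, and $-K_Y$ is big. Let $\omega$ be a generator of the one-dimensional $F'$-vector space $\bigwedge^{\dim Y}\Omega_{F'/F}$. Its order $v(\omega)$ along $v\in\Sigma_i$ is computed in the valuation ring of $v$, so it does not depend on $Y$. Consider the finite-dimensional $F$-vector space
\[
U_m:=\{h\in F'\mid v(h)\geq m\,v(\omega)\text{ for all }v\in\Sigma_i\}=H^0(Y,-mK_Y).
\]
Every $g\in G$ preserves $F$, $F'$, and $\Sigma_i$. Writing $g\omega=u_g\omega$ with $u_g\in F'^*$, we therefore have $gU_m=u_g^mU_m$.

As $-K_Y$ is big, we can choose $m$ such that the ratios of elements of $U_m$ generate $F'$ over $F$. Dividing $U_m$ by one of its nonzero elements, we obtain a finite-dimensional $F$-subspace $U\subset F'$ with
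\[
1\in U,\qquad F'=F(U),\qquad gU=w_gU\ \text{ for some }w_g\in F'^*\text{ depending on }g\in G.
\]
Let $T'$ be an $F$-basis of $U$ containing $1$, and put $M=M_{T'}$.

We claim that $G$ fixes $[M]$. Let $g\in G$, and let $E\subset X$ be a prime divisor which is not $F$-vertical. Then $\ord_E$ is trivial on $F$, so its minimum on an $F$-basis of $gU$ equals its minimum on $gU\setminus\{0\}$. Both $gT'$ and $w_gT'$ are such bases. Thus $M_{gT'}-M_{w_gT'}$ is supported on $F$-vertical divisors, and \eqref{eq:MT} gives
\[
\xi:=g[M]-[M]\in\sV_F.
\]
Since $g\xi=\xi$, we have $g^j[M]=[M]+j\xi$ for all $j\in\Z$. These are classes of effective divisors. Letting $j\to\pm\infty$, we see that $\xi$ and $-\xi$ are both pseudo-effective. Hence $\xi=0$, as claimed.

Finally, choose a finite set $T$ generating $F$. Then $TT'$ generates $F'$, and the class $[M_{TT'}]=[M_T]+[M]$ is fixed by $G$ because $[M_T]\in\sV_F$. By Lemma~\ref{lem:vertical}, $G$ acts on $\sV_{F'}$ through a finite group.
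\end{proof}

\begin{remark}
There is no such finiteness for birational maps. The maps $(x,y)\mapsto(x,h(x)y)$ with $h\in\C(x)^*$ preserve the tower given by the projections $\PP^1\times\PP^1\to\PP^1\to\operatorname{Spec}\C$. Modulo constants, they form a free abelian group of infinite rank.
\end{remark}

\section{Bounding the dimension}\label{sec:bound}

We now combine the complexes of Section~\ref{sec:complex} with the finiteness result of Section~\ref{sec:towers}. The group $\PsAut^*(X)$ is a quotient of $\PsAut(X)$ and need not act on the function field. We therefore use only those polarizations which are fixed by the kernel.

\begin{theorem}\label{thm:bound}
Let $X$ be a normal $\Q$-factorial projective variety of dimension $n$, and let $Z_0$ be as in Section~\ref{sec:mrc}. Then
\[
\vcd\PsAut^*(X)\leq c(n)+\rho(Z_0).
\]
\end{theorem}

\begin{proof}
Let $N$ be the kernel of $\PsAut(X)\to\PsAut^*(X)$. It consists of automorphisms and fixes every ample class on $X$. Pulling back such a class to a resolution, we obtain an $N$-fixed polarization of $L=\C(X)$. We call a tower \emph{admissible} if each $\Sigma_i$ is of the form $\Sigma(A_i)$ for an $N$-fixed polarization $A_i$ of $F_i$. This makes sense inductively: by Proposition~\ref{prop:structure}\eqref{it:base}, $N$ then preserves $F_{i+1}$ and fixes its polarization $H(A_i)$. In particular, the last field of an admissible tower has an $N$-fixed polarization.

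\smallskip
\noindent\emph{Claim.} Let $N\subset G\subset\PsAut(X)$ be a subgroup such that $\Gamma=G/N$ is torsion-free. Suppose that $G$ preserves an admissible tower whose last field $F$ has transcendence degree $d$. Then $\cd\Gamma\leq c(d)+\rho(Z_0)$.
\smallskip

The theorem follows from the claim, applied to the tower consisting of $L$ alone and to a torsion-free subgroup of finite index in $\PsAut^*(X)$. We prove the claim by induction on $d$.

Suppose first that $F$ is the function field of a variety that is not uniruled. This includes the case $d=0$. By Proposition~\ref{prop:structure}\eqref{it:fano} and Section~\ref{sec:mrc}, the extension $F\subset L$ defines the MRC fibration. So $F=\C(Z_0)$, and $G$ acts on $Z_0$ by pseudo-automorphisms. Let $V\subset N^1(Z_0)$ be the subspace of $N$-fixed classes. It is spanned by lattice vectors, and $\Gamma$ acts on it because $N$ is normal. The pushforward to $Z_0$ of an $N$-fixed polarization of $F$ is a big class $\beta\in V$.

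Let $G_1\subset G$ be the kernel of the action on $V$. It fixes $\beta$, so by Lemma~\ref{lem:cone} a subgroup of finite index in $G_1$ acts trivially on $N^1(Z_0)$. This subgroup acts on $Z_0$ by automorphisms. Proposition~\ref{prop:tower} now shows that $G_1/N$ is finite, hence trivial. Thus $\Gamma$ embeds in $\GL(V)$. By Lemma~\ref{lem:cone}, it acts properly discontinuously on the interior of $V\cap\Eff(Z_0)$ in $V$, which contains $\beta$. The action is free since $\Gamma$ is torsion-free. Therefore $\cd\Gamma\leq\dim V\leq\rho(Z_0)$.

Suppose now that $F$ is the function field of a uniruled variety, and let $\sA$ be the set of $N$-fixed polarizations of $F$. This set is nonempty, closed under positive linear combinations, and stable under $G$. The group $N$ acts trivially on $P(\sA)$. So $\Gamma$ acts on $|P(\sA)|$, which is contractible of dimension at most $\rho_d-1$ by Proposition~\ref{prop:contractible}.

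A simplex $\sigma$ is a chain, so its stabilizer $\Gamma_\sigma$ fixes each of its vertices. If $\Sigma$ is one of them, then the preimage of $\Gamma_\sigma$ in $G$ preserves the admissible tower obtained by appending $\Sigma$ and $F(\Sigma)$. The field $F(\Sigma)$ has transcendence degree less than $d$, and $c$ is nondecreasing. By induction, $\cd\Gamma_\sigma\leq c(d-1)+\rho(Z_0)$. From \eqref{eq:cd} we conclude that
\[
\cd\Gamma\leq(\rho_d-1)+c(d-1)+\rho(Z_0)=c(d)+\rho(Z_0).\qedhere
\]
\end{proof}

For automorphisms, the assumptions on the singularities can be dropped.

\begin{corollary}\label{cor:aut}
For every projective variety $X$ of dimension $n$ we have $\vcd\Aut^*(X)\leq c(n)+\rho(Z_0)$.
\end{corollary}

\begin{proof}
Let $\widetilde X\to X$ be a functorial resolution, see \cite[Theorem~3.36]{Kol}. The group $\Aut(X)$ acts on $\widetilde X$, and we let $\Gamma$ be its image in $\PsAut^*(\widetilde X)$. The kernel of the surjection $\Gamma\to\Aut^*(X)$ fixes the pullback of an ample class, so it is finite by Lemma~\ref{lem:cone}. A torsion-free subgroup of finite index in $\Gamma$ thus maps isomorphically onto a subgroup of finite index in $\Aut^*(X)$. Now apply Theorem~\ref{thm:bound} to $\widetilde X$.
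\end{proof}

\subsection{Solvable groups and lattices}\label{sec:lattices}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
By Mal'cev's theorem, a solvable group of integral matrices is polycyclic. The virtual cohomological dimension of a polycyclic group is its Hirsch length. This proves (1).

Let $\Lambda$ be a lattice in a simple Lie group as in (2) or (3). Let $r$ be the real rank, and let $m$ be the dimension of the symmetric space. Then $\vcd\Lambda\geq m-r$. Indeed, $\vcd\Lambda=m$ if $\Lambda$ is cocompact. If it is not cocompact and $r=1$, then it contains a cusp subgroup, which is virtually nilpotent of Hirsch length $m-1$. If $r\geq2$, then $\Lambda$ is arithmetic by Margulis' theorem, and $\vcd\Lambda$ equals $m$ minus the $\Q$-rank by \cite[Section~11.4]{BS}. Thus $m\leq c(n)+r$, which proves (2). There are at least $r$ positive restricted roots, so $m\geq2r$, and (3) follows.
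\end{proof}

\subsection{The case of surfaces}
We close by computing the constant in dimension two, and by showing that the term $\rho(Z_0)$ cannot be omitted.

\begin{proposition}\label{prop:surfaces}
We have $c(2)=8$, and there is a smooth rational surface $X$ with $\vcd\Aut^*(X)=8$.
\end{proposition}

\begin{proof}
Consider Construction~\ref{con:mmp} with $d\leq2$. If $Y$ is a curve, then $\overline Y=\PP^1$ and the Fano model has rank one. Otherwise $Z$ is a point, and $Y=W'$ can be obtained from the surface $W_0$ by a $(K_{W_0}+\Delta)$-minimal model program. On a surface, the pushforward of the nef and big class $A$ stays nef and big. So every step is $K$-negative and contracts a $(-1)$-curve. Thus $Y$ is a smooth rational surface on which $-K_Y$ is nef and big, and $\rho(Y)=10-K_Y^2\leq9$. This shows $\rho_1=1$ and $\rho_2\leq9$, so $c(2)\leq8$.

Let $X$ be the blow-up of $\PP^2$ in the base points of a general pencil of cubics. Its Mordell--Weil group $\Z^8$ acts on $X$ by translations. A nontrivial translation sends the zero section to a different $(-1)$-curve, so it acts nontrivially on $N^1(X)$. Hence $8\leq\vcd\Aut^*(X)\leq c(2)$.
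\end{proof}

\begin{example}\label{ex:elliptic}
Let $E$ be an elliptic curve, and let $C\subset E^r$ be a smooth curve which is not contained in a translate of a proper abelian subvariety. For $a\in\Z^r$ define $h_a\colon C\to E$ by $h_a(x_1,\dots,x_r)=\sum a_ix_i$. This map is nonconstant for $a\neq0$. The automorphism $(x,y)\mapsto(x,y+h_a(x))$ of $S=C\times E$ sends $C\times\{0\}$ to the graph of $h_a$. The curve $C\times\{0\}$ has self-intersection zero, while its intersection number with the graph is $\deg h_a>0$. Hence $\Z^r$ embeds in $\Aut^*(S)$, and also in $\Aut^*(S\times\PP^1)$. So there is no bound in terms of the dimension alone for arbitrary surfaces, or for uniruled threefolds.
\end{example}

\end{document}
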